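# The HOMFLY invariant of a homology 3-sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every coloured link in an integral homology sphere, we show that the $SU(N)$ Witten–Reshetikhin–Turaev invariants of all ranks and all levels are values of a single two-variable invariant, which extends the coloured HOMFLY polynomial. This proves a corrected form of a conjecture of Habiro. We also show that the value of the Habiro–Lê $sl_N$ invariant at a root of unity of order $r$ depends only on $N \bmod r$, which identifies all of its values.

## 1. Introduction

Morton and Lukac [ML] computed the decorated Hopf link in two variables, that is, for all ranks at once. One of their motivations was its role in constructing $SU(N)$ invariants of 3-manifolds. Those invariants are defined for one rank and one root of unity at a time. We show that, for integral homology spheres, they too come from a two-variable invariant.

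We use the conventions of [ML], with $a=v^{-1}$, $q=s^2$ and $t=a^2$. Write $\langle L;y_1,\dots,y_m\rangle$ for the framed HOMFLY polynomial of a decorated link, and $\langle y,z\rangle$ for that of the Hopf link. "Rank $N$" means the substitution $a=s^N$. It gives the $U_s(gl_N)$ invariant, in which the decoration $Q_\mu$ becomes the irreducible module $V_\mu$, or $0$ if $\mu$ has more than $N$ rows.

Throughout, $M$ is an oriented integral homology sphere, and $K\subset M$ is a framed oriented link, possibly empty, coloured by partitions $\mu^i$. For $r>N\ge1$, let $\tau_{N,r}(M,K)$ be the $SU(N)$ Witten–Reshetikhin–Turaev (WRT) invariant at $s=e^{\pi i/r}$. We normalise it to be $1$ on $(S^3,\emptyset)$ and multiply it by the usual $gl_N$ correction
$$\exp\Big(\tfrac{\pi i}{rN}\sum_{i,j}\operatorname{lk}(K_i,K_j)\,|\mu^i||\mu^j|\Big).$$
A colour $\mu$ means the class of $V_\mu$ in the Verlinde ring. The $SU(1)$ theory is trivial.

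### Previous results

* **One rank, all levels.** Habiro [H3] for $N=2$, and Habiro–Lê [HL] in general, constructed $J^N_M\in\widehat{\mathbb Z[q]}=\varprojlim\mathbb Z[q]/((q;q)_n)$ with $J_M^N(e^{2\pi i/r})=\tau_{N,r}(M)$. Put $J^1_M=1$. Beliakova–Gorsky [BG] obtained cyclotomic expansions and universal Kirby colours for each fixed $gl_N$.
* **All ranks, near $q=1$.** The Taylor coefficients of $J^N_M$ at $q=1$ are polynomials in $N$, because they come from the LMO invariant [KLO]. Power series versions of HOMFLY theory for homology spheres are due to Kalfagianni–Lin and to Tsuji.
* **All ranks and all levels.** Habiro conjectured [O, Conjecture 7.30] that the $J^N_M$ are the values at $t=q^N$ of one element of $\varprojlim_n\widehat{\mathbb Z[q]}[t]/((t-q)\cdots(t-q^n))$.

I know of no earlier solution of this last unification problem. References, including the wording of the conjecture, are from memory.

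### New results

Coloured HOMFLY polynomials lie in the ring
$$\mathcal R=\{f\in\mathbb Q(s)[a^{\pm1}] : f(s^N,s)\in\mathbb Z[s^{\pm1}]\text{ for all }N\ge1\},$$
a version of the Harman–Hopkins ring of quantum integer-valued polynomials. Call a finite product $P$ of cyclotomic polynomials in $s$, taken up to sign, a *modulus*. Put $\widehat{\mathcal R}=\varprojlim_P\mathcal R/P\mathcal R$. Thus, modulo any $P$, an element of $\widehat{\mathcal R}$ is given in all ranks by one Laurent polynomial in $a$.

**Theorem 1.** *There is a unique $\mathbf H(M,K)\in\widehat{\mathcal R}$ such that*
$$\big(\mathbf H(M,K)|_{a=s^N}\big)\big|_{s=e^{\pi i/r}}=\tau_{N,r}(M,K)\qquad\text{for all } r>N\ge1.$$
*It is a topological invariant. It satisfies the framed HOMFLY skein relations on components coloured by one box, and for $M=S^3$ it is the coloured HOMFLY polynomial. Moreover $\mathbf H(M,\emptyset)|_{a=s^N}=J^N_M$.*

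**Theorem 2.** *Let $\zeta$ be a root of unity of order $r$.*

1. *Every Taylor coefficient of $J^N_M$ at $q=\zeta$ is a polynomial in $N$ on each residue class modulo $r$.*
2. *Let $N\equiv N_0 \pmod r$ with $0\le N_0<r$. Then $J^N_M(\zeta)=1$ if $N_0=0$. Otherwise $J^N_M(\zeta)=J^{N_0}_M(\zeta)$, the $SU(N_0)$ WRT invariant at $\zeta$.*
3. *There are $b_k(M)\in\widehat{\mathbb Z[q]}$ **tending to $0$** such that, for all $N\geq1$,*
$$J^N_M=\sum_{k\ge0}b_k(M)\prod_{j=1}^k\frac{t-q^j}{q^{k+1}-q^j}\ \bigg|_{t=q^N}.$$
4. *If the Casson invariant of $M$ is nonzero, there is no such expansion without denominators, even if the coefficients are not required to tend to $0$.*

Part 4 is an easy observation. It shows that Habiro's conjecture needs correcting, and part 3 is the corrected statement.

Part 2 gives congruences between WRT invariants of different groups. If $\eta$ has prime power order, then
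$$J^N_M(\zeta\eta)\equiv J_M^{N_0}(\zeta)\pmod{1-\eta},$$
where $J^0_M=1$. For example, the $SU(7)$ invariant at a 15th root of unity is congruent, modulo $\sqrt{-3}$, to the $SU(2)$ invariant at a 5th root of unity.

### Method

We diagonalise the Morton–Lukac matrix and obtain an explicit two-variable decoration that performs surgery (§2). The main step (§§3–5) shows that a component of a boundary link is at least as divisible as a component of a Hopf link. This estimate loses no constant depending on $N$, so surgery sums converge uniformly in the rank (§6).

The basis in §2 is a two-variable form of the interpolation polynomials of Okounkov used in [BG]. The mean seminorm in §3 adapts the square-root integral form of [HL]. The estimate in §5 is modelled on Suzuki's $sl_2$ theorem [Su].

## 2. Diagonalising the Hopf link

In rank $N$, a *colour* is a linear combination of the $V_\mu$ with $\mu\in\mathbb Z^N$ dominant. We identify it with its character, a symmetric Laurent polynomial in $x_1,\dots,x_N$. For any $\mu\in\mathbb Z^N$ put
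$$|\mu|=\sum\mu_i,\qquad \tilde\mu_i=\mu_i+N-i,\qquad x(\mu)=(s^{1-N}q^{\tilde\mu_i})_{i}.$$
Let $d_\mu$ be the quantum dimension of $V_\mu$, and let $\theta_\mu=s^{\sum\mu_i(\mu_i+N+1-2i)}$ be its twist. The formula of [ML, §4], extended to all dominant weights by tensoring with the determinant, is
$$\langle y,V_\mu\rangle=d_\mu\,y(x(\mu)).\tag{1}$$

Write $\mathsf s_\lambda$ for Schur functions, $\mathrm{cn}$ and $\mathrm{hl}$ for the content and hook length of a cell, and $n(\lambda)=\sum(i-1)\lambda_i$. Let $\rho_z$ be the specialisation sending the $k$th power sum to $-1/(1-z^k)$. By [Mac, I.3],
$$\rho_z(\mathsf s_\lambda)=(-1)^{|\lambda|}z^{n(\lambda')}\prod_\lambda(1-z^{\mathrm{hl}})^{-1}.$$

Choose $\sigma\in\{s,-s\}$ and define, in two variables,
$$F_\lambda=\sum_{\mu\subseteq\lambda}\rho_q(\mathsf s_{\lambda/\mu})\prod_{\lambda/\mu}(1-tq^{\mathrm{cn}})\,(a/s)^{|\mu|}Q_\mu,$$
$$D_\lambda=\prod_\lambda tq^{\mathrm{cn}-1}(tq^{\mathrm{cn}}-1),\qquad 
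\gamma_\lambda=\frac{\sigma^{n(\lambda')}}{\prod_\lambda tq^{\mathrm{cn}-1}(1-\sigma^{\mathrm{hl}})}.$$
Define the modified twist $\vartheta_\mu=(-\sigma/a)^{|\mu|}\theta_\mu$. It equals $\theta_\mu$ when $|\mu|=0$.

**Lemma 1.** *The coefficients of $F_\lambda$ lie in $\mathcal R$. In rank $N$, both $F_\lambda$ and $D_\lambda$ vanish if $\lambda$ has more than $N$ rows. Otherwise, for every dominant $\mu$,*
$$\langle F_\lambda,V_\mu\rangle=s^{(1-N)|\mu|}D_\lambda\det\left[\binom{\tilde\mu_i}{\tilde\lambda_j}_q\right]\in D_\lambda\,\mathbb Z[s^{\pm1}].\tag2$$
*For a partition $\mu$ with at most $N$ rows, the following sum is finite and*
$$\sum_\lambda\gamma_\lambda F_\lambda(x(\mu))=\vartheta_\mu.\tag3$$

*Proof.* Suppose $\lambda$ contains the cell $(N+1,1)$. In each term of $F_\lambda$, this cell lies either in $\mu$ or in $\lambda/\mu$, and either way the term vanishes. The same cell makes $D_\lambda$ vanish.

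Otherwise put $u_i=s^{N-1}x_i$ and $p_k(u)=\prod_{j=0}^{k-1}(u-q^j)$. The $q$-binomial theorem gives
$$p_k(u)=\sum_j\frac{(q;q)_k}{(q;q)_j}\,\rho_q(\mathsf s_{(k-j)})\,u^j .$$
By Cauchy–Binet and the skew Jacobi–Trudi formula,
$$F_\lambda=\det\big[p_{\tilde\lambda_j}(u_i)\big]\Big/\prod_{i<j}(u_i-u_j).$$
So the coefficients of $F_\lambda$ are integral in all large ranks. They are then integral in every rank, since for $f\in\mathbb Q(s)[a^{\pm1}]$ the sequence $f(s^N,s)$ satisfies a recurrence whose characteristic polynomial is a product of factors $T-s^j$.

Formula (2) follows from (1), Weyl's formula for $d_\mu$, and the identities
$$p_k(q^n)=p_k(q^k)\tbinom nk_q\quad(n\in\mathbb Z),\qquad p_k(q^k)=q^{k-1}(q^k-1)\,p_{k-1}(q^{k-1}).$$
For a partition $\mu$, the determinant in (2) is $0$ unless $\lambda\subseteq\mu$, and it is $1$ if $\lambda=\mu$. Symmetry of the Hopf pairing therefore gives $\langle F_\lambda,F_\nu\rangle=\delta_{\lambda\nu}D_\lambda$.

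Let $\Theta$ be the linear functional $V_\mu\mapsto\vartheta_\mu d_\mu$. By the hook-content formula,
$$\Theta\big((a/s)^{|\mu|}V_\mu\big)=\sigma^{|\mu|}\rho_q(\mathsf s_\mu)\prod_\mu(1-tq^{\mathrm{cn}}).$$
Since $(1+\sigma^k)/(1-q^k)=1/(1-\sigma^k)$, we have
$$\sum_\mu\rho_q(\mathsf s_{\lambda/\mu})\,\sigma^{|\mu|}\rho_q(\mathsf s_\mu)=\rho_\sigma(\mathsf s_\lambda).$$
Hence $\Theta(F_\lambda)=\gamma_\lambda D_\lambda$. The nonzero $F_\lambda$ form a basis of the symmetric polynomials, so $\Theta=\sum\gamma_\lambda\langle F_\lambda,\cdot\rangle$ on that space. This is (3). ∎

Put $F^+_\lambda=F_\lambda$ and $\gamma^+_\lambda=\gamma_\lambda$. Define $F^-_\lambda$ and $\gamma_\lambda^-$ by inverting $a$ and $s$ in the coefficients and reversing the orientation of each $Q_\mu$. The corresponding versions of (2) and (3) are obtained by inverting $s$. In particular, (3) then produces $\vartheta_\mu^{-1}$.

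Let $\xi$ be a root of unity and let $r$ be the order of $\xi^2$. Put
$$s=\xi e^\hbar,\qquad \mathbb K=\mathbb C((\hbar)),\qquad \mathcal O=\mathbb C[[\hbar]],$$
and let $|\cdot|$ be an $\hbar$-adic absolute value. Call $\sigma$ *good at $\xi$* if its value at $s=\xi$ has even order, which is then $2r$. At least one of $s,-s$ is good at each $\xi$.

**Lemma 2.** *In every rank, $P_\lambda=\prod_\lambda(1-\sigma^{\mathrm{hl}})$ divides $D_\lambda$. At each $\xi$ we have $|D_\lambda|\to0$ as $|\lambda|\to\infty$, uniformly in $N$. If $\sigma$ is good at $\xi$, then*
$$|\gamma_\lambda^\pm|\,|D_\lambda|^{1/2}\le1.\tag4$$

*Proof.* By the hook-content formula, $\prod_\lambda(1-q^{\mathrm{hl}})$ divides $D_\lambda$. This gives the first claim.

The contents of $\lambda$ include $\lambda_1+\lambda_1'-1$ consecutive integers. So $D_\lambda$ vanishes to order at least $\lfloor(\lambda_1+\lambda'_1-1)/r\rfloor$ in every rank.

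Let $w_e$ be the number of hook lengths divisible by $e$. Then $\gamma_\lambda^\pm$ has a pole of order $w_{2r}$, and $D_\lambda$ has order at least $w_r$. The $r$-quotient of $\lambda$ has $w_r$ cells, of which $w_{2r}$ have even hook length. At most half the hook lengths of any partition are even [Mac, I.1, Ex. 8]. Thus $2w_{2r}\le w_r$. ∎

## 3. Three seminorms

In §§3–5 we fix $N$, $\xi$ and a good $\sigma$.

### 3.1 Lattices

Modules are finite-dimensional type 1 weight modules of $U_s(gl_N)$ over $\mathbb K$. They form a semisimple ribbon category. A *lattice* is a finitely generated $\mathcal O$-submodule that is a sum of weight spaces and is stable under Lusztig's divided powers. Every module is spanned by a lattice. Duals and tensor products of lattices are lattices, and the operators of framed tangles preserve them [Lu].

Let $\pi$ denote the projection onto invariants, and put $C=|\hbar|^{-N(N-1)/2}$.

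**Lemma 3.** *On every lattice, $\pi$ has norm at most $C$.*

*Proof.* On the zero weight space, $\pi$ is the extremal projector. By the formula of Khoroshkin–Tolstoy [KT], it is an ordered product, over $i<j$, of operators
$$\sum_{n\ge0}\pm s^{*}\binom{n+j-i}{n}_q^{-1}\mathsf F_{ij}^{(n)}\mathsf E_{ij}^{(n)}.$$
Here $s^*$ denotes a power of $s$, and $\mathsf E_{ij}^{(n)},\mathsf F_{ij}^{(n)}$ are divided powers of root vectors. Gaussian binomial coefficients have only simple zeros, so each factor has norm at most $|\hbar|^{-1}$. ∎

### 3.2 The algebra of matrix coefficients

Let $A=\bigoplus_\mu V_\mu^*\otimes V_\mu$, with its canonical module maps $i_V:V^*\otimes V\to A$. Give the summand indexed by $\mu$ the degree $|\mu|$.

A *bottom tangle* $T$ consists of $n$ framed arcs, the $j$th joining the bottom points $2j-1$ and $2j$. Its operators define an invariant functional $Z_T:A^{\otimes n}\to\mathbb K$. The invariant elements of $A$ are the colours: inserting one closes the corresponding arc with that colour.

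We use the standard structure of Majid and Lyubashenko [KL]. The module $A$ is a braided Hopf algebra with braiding $\psi$, and:

* the coproduct $\Delta$ inserts a cup, cutting an arc in two;
* the product $\nabla$ runs two arcs in parallel;
* the invertible antipode $S$ gives the two ends of an arc a half twist;
* the counit $\epsilon$ is the trivial arc.

Let $\theta^\pm:A\to\mathbb K$ be the trivial arc with framing $\pm1$. Let $h_\pm:A\otimes A\to\mathbb K$ be the clasp of linking number $\pm1$. One of the two clasps, which we call $h$, is a Hopf pairing:
$$\begin{aligned}h(\nabla(f\otimes f'),g)&=\sum h(f',g_{(1)})\,h(f,g_{(2)}),\\ h(f,\nabla(g\otimes g'))&=\sum h(f_{(2)},g)\,h(f_{(1)},g'),\\ h(Sf,g)&=h(f,Sg),\qquad h(f,1)=\epsilon(f).\end{aligned}\tag5$$
By the symmetries of the clasp, each of $h_\pm$ and $h_\pm\psi^{-1}$ has the form $h\circ(1\otimes S^j)$ for some integer $j$.

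Every module $X$ also has natural coactions
$$\delta_R:X\to X\otimes A,\qquad \delta_L:X\to A\otimes X,$$
obtained by inserting a cup and applying $i_X$ or $i_{X^*}$.

Finally we use Habiro's generation theorem [H2]: bottom tangles are generated by trivial arcs, $\pm1$-framed arcs and clasps, under braiding and joining of adjacent arcs. Consequently:

**(G)** Every $Z_T$ is a composite of maps $1\otimes g\otimes1$ with $g\in\{\epsilon,\Delta,\psi^{\pm1},h_\pm,\theta^\pm\}$.

### 3.3 The integral norm and its dual

Let $A_0$ be the sum of the images $i_V(\Lambda^*\otimes\Lambda)$ over all modules $V$ and spanning lattices $\Lambda$. It spans $A$. It contains no $\mathbb K$-line, because matrix coefficients of lattices take integral values on Lusztig's integral form. So $A_0$ is the unit ball of a norm $\|\cdot\|_0$. All the operations above preserve $A_0$, since they are induced by tangles.

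Define the seminorm
$$\|f\|_1=\sup_{g\in A_0}|h(f,g)|=\sup_{g\in A_0}|h_\pm(f,g)|\le\|f\|_0,$$
and let $A_1$ be its unit ball. Since $h$ is invariant, $A_1$ is stable under divided powers and weight projections. Hence both $A_0$ and $A_1$ are directed unions of lattices.

We record a duality fact.

**(D)** If $E\subset A$ is finite-dimensional and $\phi\in E^*$ satisfies $|\phi|\le\|\cdot\|_1$, then $\phi=h_+(\cdot,g)|_E$ for some $g\in A_0$.

Indeed, these restrictions form a finitely generated free $\mathcal O$-module, say with basis $\phi_j$. Then $\|f\|_1=\max_j|\phi_j(f)|$ on $E$, so $\phi$ is an $\mathcal O$-combination of the $\phi_j$.

Tensor products carry the usual ultrametric tensor seminorms, for which products of orthogonal bases are orthogonal. We write $\|\cdot\|_{i,j}$ for the tensor product of $\|\cdot\|_i$ and $\|\cdot\|_j$. A *contraction* is a map of norm at most $1$.

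**Lemma 4.** *The maps $\Delta,\nabla,S^{\pm1},\psi^{\pm1},\epsilon$ are contractions for $\|\cdot\|_1$. The pairings $h_\pm$ are contractions for both $\|\cdot\|_{1,0}$ and $\|\cdot\|_{0,1}$. Moreover*
$$\delta_R(A_1)\subset A_1\otimes A_0,\qquad\delta_L(A_1)\subset A_0\otimes A_1.\tag6$$

*Proof.* For $\Delta,\nabla,S^{\pm1},\epsilon$, use (5). By (D), the seminorm $\|\cdot\|_{1,1}$ can be tested against pairs of elements of $A_0$.

Since $A_0$ and $A_1$ are unions of lattices, $\psi^{\pm1}(A_i\otimes A_j)\subset A_j\otimes A_i$. For the same reason (6) holds: $\delta_R$ sends any lattice $\Lambda$ into $\Lambda\otimes A_0$, and similarly for $\delta_L$.

Finally, $h_\pm$ is integral on $A_1\otimes A_0$ by definition. It is integral on $A_0\otimes A_1$ because $h_\pm=h(1\otimes S^j)\psi$. ∎

For a colour $y$, let $\hat y_W$ be the operator that encircles a $W$-coloured strand by $y$. On $V_\mu$ it is the scalar $y(x(\mu))$. The functional $h_+(y,\cdot)$ records its matrix coefficients. Thus $\|y\|_1$ is the supremum of the norms of $\hat y$ on all lattices.

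Checking on irreducible $W$ gives
$$\hat y_W=\sum_\mu\langle y,V_\mu\rangle\operatorname{ptr}_{V_\mu^*}\big(\pi_{W\otimes V_\mu^*}\big),$$
where $\operatorname{ptr}$ is the partial quantum trace. Lemmas 1 and 3 now give
$$\|F^\pm_\lambda\|_0\le1,\qquad\|F_\lambda^\pm\|_1\le C|D_\lambda|.\tag7$$

### 3.4 The mean seminorm

The *mean* of two ultrametric seminorms $\|\cdot\|'$ and $\|\cdot\|''$ is
$$f\longmapsto\inf_{f=\sum f_j}\ \max_j\sqrt{\|f_j\|'\,\|f_j\|''},$$
the infimum being over finite decompositions. A linear map that is a contraction for the first seminorms and for the second seminorms is a contraction for their means.

A common orthogonal basis $(e_i)$ is orthogonal for the mean, with values $\sqrt{\|e_i\|'\|e_i\|''}$. For the upper bound, decompose in the basis. For the lower bound, apply the coordinate functionals.

Let $\|\cdot\|_{1/2}$ be the mean of $\|\cdot\|_0$ and $\|\cdot\|_1$. On every finite-dimensional subspace these two have a common orthogonal basis, by the elementary divisor theorem. Taking product bases and exhausting $A$ by such subspaces, we get two facts:

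* On $A^{\otimes n}$, the tensor power of $\|\cdot\|_{1/2}$ is the mean of the tensor powers of $\|\cdot\|_0$ and $\|\cdot\|_1$.
* On $A\otimes A$, it is also the mean of $\|\cdot\|_{1,0}$ and $\|\cdot\|_{0,1}$.

Lemma 4 therefore implies:
$$\Delta,\ \nabla,\ S^{\pm1},\ \psi^{\pm1},\ \epsilon,\ h_\pm\quad\text{are contractions for }\|\cdot\|_{1/2}.\tag8$$

## 4. The twist

**Lemma 5.** *The series $\omega^\pm=\sum_\lambda\gamma_\lambda^\pm F_\lambda^\pm$ converges in the $\|\cdot\|_1$-completion of the space of colours. Encircling by $\omega^\pm$ acts on every $V_\mu$ by $\vartheta_\mu^{\pm1}$, and $\|\omega^\pm\|_1\le1$.*

*Proof.* By (4) and (7), the terms have seminorm at most $C|D_\lambda|^{1/2}$, which tends to $0$.

For partitions $\mu$ the eigenvalue is given by (3). For a general dominant $\mu$, consider $\mu+j\mathbf 1$, where $\mathbf 1=(1,\dots,1)$ and $j\in\mathbb Z$. The eigenvalue series converges uniformly in $j$, so each of its $\hbar$-coefficients is a quasi-polynomial in $j$. The same is true of $\vartheta^{\pm1}_{\mu+j\mathbf 1}$. The two agree for large $j$, hence for all $j$.

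The modified twist preserves all lattices, so $\|\omega^\pm\|_1\le1$. ∎

**Lemma 6.** *For every bottom tangle $T$ and every $f\in A^{\otimes n}$ that is homogeneous in each factor, $|Z_T(f)|\le\|f\|_{1/2}$.*

*Proof.* Let $\vartheta^\pm=h_+(\omega^\pm,\cdot)$ be the functional on $A$ given by the modified twist. By (4) and (7), every term of $\omega^\pm$ has mean seminorm at most $C^{1/2}$. By (8), $\vartheta^\pm$ has finite norm $B$ with respect to $\|\cdot\|_{1/2}$.

The ribbon identity $\theta_{V\otimes W}=(\theta_V\otimes\theta_W)\psi^2$ also holds for the modified twist, because degrees add. In terms of $A$ it reads
$$\vartheta^\pm\otimes\vartheta^\pm=\vartheta^\pm\circ\nabla'\circ(1\otimes h_\mp\otimes1)\circ(\Delta\otimes\Delta),$$
where $\nabla'$ is $\nabla$ or $\nabla\psi^{-1}$, depending on the sign. By (8), $B^2\le B$. Hence $B\le1$.

On each homogeneous part of $A$, the functional $\theta^\pm$ is a unit multiple of $\vartheta^\pm$. Every map in (G) preserves homogeneity in each factor. So (G) and (8) prove the lemma. ∎

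## 5. The boundary link estimate

For a colour $y$ put
$$\|y\|_H=\sup_{\mu\text{ dominant},\ |\mu|=0}|\langle y,V_\mu\rangle|\ \le\ \|y\|_1 .$$
By (2),
$$\|F_\lambda^\pm\|_H\le|D_\lambda|.\tag9$$
Unlike (7), this bound contains no constant depending on $N$.

Call a pair of links $(L,K)$ in $S^3$ *admissible* if the components $L_1,\dots,L_m$ of $L$ are $0$-framed and bound disjoint connected Seifert surfaces, all disjoint from $K$.

**Theorem 3.** *Let $(L,K)$ be admissible, and give $K$ colours in $A_0$. For all colours $y_1,\dots,y_m$ on $L$ and every $j$,*
$$|\langle L\cup K;y_1,\dots,y_m\rangle|\le\|y_j\|_H\prod_{i\ne j}\|y_i\|_1 .$$

*Proof.* We may assume that the colours of $K$ are homogeneous.

**Step 1: a bound using only $\|\cdot\|_1$.** Put the Seifert surfaces in disc-and-band form, with the discs along the bottom. The cores of the bands, together with the cut-open components of $K$, form a bottom tangle $T'$. Cutting open $L\cup K$ gives a bottom tangle $T$ with
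$$Z_T=Z_{T'}\circ\Big(\bigotimes_i Y^{\otimes g_i}\Delta^{(g_i)}\otimes\mathrm{id}\Big).$$
Here $g_i$ is the genus, $\Delta^{(g)}:A\to A^{\otimes g}$ is the iterated coproduct, and $Y:A\to A\otimes A$ is induced by the boundary of a disc with two interlaced bands. This is Habiro's commutator [H2]. It has two factorisations:
$$Y=(1\otimes\nabla)(1\otimes S\otimes1)(\delta_L\otimes1)\Delta=(\nabla\otimes1)(1\otimes S\otimes1)(1\otimes\delta_R)\Delta.\tag{10}$$

To check them, number the strands entering the bands $1,\dots,8$. The first band joins 1 to 4 and 2 to 3. The second joins 5 to 8 and 6 to 7. Below the bands, the pair 5, 6 crosses the pair 3, 4, and cups join 2–5, 6–3 and 4–7.

Pull the cup 2–5 down to the bottom. This is $\Delta$, and it cuts the arc in two. The ends of the first piece run in parallel through the first band ($\delta_L$) and then make a half twist ($S$). Both pieces then pass side by side through the second band ($\nabla$). This gives the first formula. Rotating the picture by $180^\circ$ about the vertical axis gives the second. The opposite crossing convention replaces $\nabla,S$ by $\nabla\psi^{-1},S^{-1}$, which does not affect the argument.

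By (10) and Lemma 4, $Y(A_1)$ lies in both $A_0\otimes A_1$ and $A_1\otimes A_0$. Taking the mean gives
$$\|Yf\|_{1/2}\le\|f\|_1 .$$
Also $Yf$ has degree $(0,0)$, since each band carries two oppositely oriented strands of the same colour. With the colours of $K$ inserted, Lemma 6 gives
$$|Z_T(f_1\otimes\dots\otimes f_m)|\le\prod_i\|f_i\|_1\qquad\text{for all }f_i\in A.\tag{11}$$

**Step 2: improving one factor.** Take $j=1$. By (11) and scaling, it suffices to treat the case $\|y_i\|_1=1$ for $i>1$. Put
$$\phi(f)=Z_T(f\otimes y_2\otimes\dots\otimes y_m).$$
This is an invariant functional with $|\phi|\le\|\cdot\|_1$. On $V_\mu^*\otimes V_\mu$ it is a scalar $\phi_\mu$ times evaluation. Since $L_1$ has zero framing and zero linking numbers, $\phi_{\mu+\mathbf 1}=\phi_\mu$. We will approximate $\mu\mapsto\phi_\mu$ by an integral symmetric Laurent polynomial of degree zero.

For each dominant $\mu$, take an extreme weight vector $w$ of $V_\mu$ and its dual vector $w^*$. Choose $w$ highest or lowest so that the first $R$-matrix in the clasp $h_+$ acts on it diagonally. By triangularity, only the diagonal parts of both $R$-matrices contribute to $h_+(w^*\otimes w,g)$. Hence
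$$h_+(w^*\otimes w,g)=G_g(x(\mu))$$
for a Laurent polynomial $G_g$, independent of $\mu$, whose coefficients are bounded by $\|g\|_0$. If $g$ is invariant, then $G_g$ is symmetric by (1).

Fix $n$. Choose a cube $\mathcal Z\subset\mathbb Z^N$ of dominant weights with $rn$ points on each side. Let $\mathcal B$ be the union of $\mathcal Z$, $\mathcal Z+\mathbf 1$ and the set of highest weights occurring in $y_1$.

By (D), there is $g\in A_0$ with $\phi=h_+(\cdot,g)$ on $\bigoplus_{\mu\in\mathcal B}V_\mu^*\otimes V_\mu$. Since $\phi$ is invariant, the same identity holds for $\pi g$. Put $G=G_g$ and $G'=G_{\pi g}$. Then:

* $G$ has coefficients in $\mathcal O$;
* $G'$ is symmetric, with coefficients bounded by $C$;
* $G(x(\mu))=G'(x(\mu))=\phi_\mu$ for $\mu\in\mathcal B$.

Let $T_i$ be the shift in $\mu_i$. The values at $x(\mu)$ of any integral Laurent polynomial are annihilated modulo $\hbar^n$ by $(T_i^r-1)^n$. So if they vanish on $\mathcal Z$, they vanish modulo $\hbar^n$ on all of $\mathbb Z^N$.

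Apply this, after scaling, to $G-G'$ and to $G(qx)-G(x)$. It follows that
$$G_0(x)=G(s^{1-N}x/x_N)$$
differs from $G'$ by at most $C|\hbar|^n$ at every point $x(\mu)$, $\mu\in\mathbb Z^N$. Here we used $G_0(x(\mu))=G(x(\mu-\mu_N\mathbf 1))$. The polynomial $G_0$ is integral and homogeneous of degree zero.

With $x^\delta=\prod_i x_i^{N-i}$, put
$$z=\frac{\sum_{p\in S_N}\operatorname{sgn}(p)\,p(x^\delta G_0)}{\sum_{p\in S_N}\operatorname{sgn}(p)\,p(x^\delta)}.$$
This is an $\mathcal O$-combination of modules $V_\nu$ with $|\nu|=0$. Therefore $|\langle y_1,z\rangle|\le\|y_1\|_H$.

The set of points $x(\mu)$ is stable under permutations, and $G'$ is symmetric. So $z(x(\mu))\to\phi_\mu$ as $n\to\infty$, for each of the finitely many $V_\mu$ occurring in $y_1$. By (1), $\langle y_1,z\rangle\to\phi(y_1)$. Thus $|\phi(y_1)|\le\|y_1\|_H$. ∎

By continuity, the link invariant and Theorem 3 extend to the $\|\cdot\|_1$-completion of the space of colours.

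## 6. Proof of Theorem 1

### Surgery presentation

Every integral homology sphere is obtained by surgery with coefficients $\kappa_i=\pm1$ on a boundary link $L\subset S^3$. This follows from Morita's theorem [Mo] that it can be obtained by regluing a Heegaard splitting of $S^3$ by a product of separating Dehn twists: place the twisting curves on parallel copies of the Heegaard surface.

Each surgery removes a thickened Seifert surface, which is a handlebody, and reglues it by a Dehn twist. By general position, $K\subset M$ can be isotoped off these handlebodies. So $(M,K)$ is presented by an admissible pair $(L,K)$ together with signs $\kappa_i$. The linking numbers of $K$ are the same in $M$ and in $S^3$.

### Local invariants

For each $N$ and $\xi$, choose a good $\sigma$ and define
$$I_{N,\xi}=\langle L\cup K;\omega^{-\kappa_1},\dots,\omega^{-\kappa_m}\rangle.\tag{12}$$
By Lemma 5 and Theorem 3, this lies in $\mathcal O$. Changing one colour at a time in Theorem 3 gives a replacement rule.

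**(R)** If $\|y^\pm\|_1\le1$, then replacing every $\omega^\pm$ in (12) by $y^\pm$ changes the value by at most $\max_\pm\|\omega^\pm-y^\pm\|_H$.

For $|\mu|=0$, Lemma 5 gives $\langle\omega^\pm,V_\mu\rangle=\theta_\mu^{\pm1}d_\mu$, which does not involve $\sigma$. By (R), $I_{N,\xi}$ is independent of the choice of good $\sigma$.

### Comparison with the WRT invariant

Let $\xi=e^{\pi i/r}$ with $r>N$. Let $\nu$ range over the $SU(N)$ weights of level $r-N$, regarded as partitions with $\nu_N=0$. Write $\bar d_\nu,\bar\theta_\nu\in\mathbb C$ for their $SU(N)$ dimensions and twists at $\xi$, and put
$$\Omega^\pm=\frac{\sum_\nu\bar d_\nu\bar\theta_\nu^{\mp1}V_\nu}{\sum_\nu\bar d_\nu^{\,2}\bar\theta_\nu^{\mp1}}\in A_0 .$$
By definition, $\tau_{N,r}(M,K)$ is the value at $\hbar=0$ of (12) with $\Omega^\pm$ in place of $\omega^\pm$.

The twisting property of the Kirby colour gives
$$\langle\Omega^\pm,V_\mu\rangle\equiv\theta_\mu^{\pm1}d_\mu\pmod\hbar\qquad(|\mu|=0).$$
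This includes weights outside the alcove. Indeed, the $SU(N)$ twisting property holds for tensor products of exterior powers, and these span the representation ring over $\mathbb Z$.

Thus $\|\omega^\pm-\Omega^\pm\|_H<1$, and (R) gives
$$I_{N,\xi}\equiv\tau_{N,r}(M,K)\pmod\hbar.\tag{13}$$

### One approximation for all ranks

For $f\in\mathcal R$ and a modulus $P$, write $f\equiv I\pmod P$ if
$$|f(s^N,s)-I_{N,\xi}|\le|P|\qquad\text{for all }N\text{ and }\xi .$$
This condition is automatic when $P(\xi)\ne0$. Since moduli are monic, an element of $\mathcal R$ that is bounded by $|P|$ for all $N,\xi$ lies in $P\mathcal R$.

**Claim.** *For every modulus $P$ there is $f\in\mathcal R$ with $f\equiv I\pmod P$. It can be chosen as a $\mathbb Q(s)[t^{\pm1}]$-combination of the polynomials $\langle L\cup K;F^{-\kappa_1}_{\lambda^1},\dots,F^{-\kappa_m}_{\lambda^m}\rangle$.*

We use induction on $m$, allowing $K$ to be decorated by $\mathcal R$-combinations of the $Q_\mu$ with either orientation. For $m=0$, take the HOMFLY polynomial of $K$.

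For $m>0$, put $\gamma_\lambda'=\gamma_\lambda^{-\kappa_m}$. Let $I_\lambda$ be the local invariant obtained by regarding $L_m$ as part of $K$ and decorating it by $F_\lambda^{-\kappa_m}$. Theorem 3, applied to all of $L$, and (9) give
$$|I_\lambda|\le|D_\lambda|\qquad\text{for all }N\text{ and }\xi.\tag{14}$$

First suppose that one choice of $\sigma$ is good at every root of $P$. By induction, choose $f_\lambda\equiv I_\lambda\pmod{PP_\lambda}$. By (14) and Lemma 2, $f_\lambda\in P_\lambda\mathcal R$. Therefore $\gamma'_\lambda f_\lambda\in\mathcal R$, and it differs from $\gamma_\lambda'I_\lambda$ by at most $|P|$.

At every root of $P$ we have, by (4) and (14),
$$I=\sum_\lambda\gamma'_\lambda I_\lambda,\qquad|\gamma'_\lambda I_\lambda|\le|D_\lambda|^{1/2}.$$
These bounds tend to zero **uniformly in $N$**. So a sufficiently large finite sum $\sum\gamma'_\lambda f_\lambda$ is the required $f$.

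In general, write $P=P_1P_2P_4$, where the roots of the three factors have orders that are odd, $2\bmod4$ and $0\bmod 4$ respectively. The resultant of $P_1$ and $P_2$ is, up to sign, a power of $2$. So $2$ is nilpotent in $\mathbb Z[s]/(P_1,P_2)$. Since $P_1(-s^2)\equiv P_1(s)^2\pmod2$, some power $U$ of $P_1(-s^2)$ satisfies
$$U=\alpha P_1+\beta P_2,\qquad\alpha,\beta\in\mathbb Z[s].$$
All roots of $U$ have order divisible by $4$. The case already treated, with $\sigma=s$ and $\sigma=-s$, gives
$$f_+\equiv I\pmod{P_2P_4U},\qquad f_-\equiv I\pmod{P_1P_4U}.$$
Then $f_+-f_-=P_4Ue$ for some $e\in\mathcal R$. The element
$$f=f_+-\beta P_2P_4e=f_-+\alpha P_1P_4e$$
satisfies $f\equiv I\pmod P$. This proves the Claim.

The approximations are unique modulo $P\mathcal R$, so they define an element $\mathbf H\in\widehat{\mathcal R}$. Its rank $N$ expansion at $\xi$ is $I_{N,\xi}$. By (13), it has the required values.

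### Uniqueness and invariance

An element of $\widehat{\mathcal R}$ is determined by its specialisations in $\widehat{\mathbb Z[s]}$, one for each rank. Suppose $g\in\widehat{\mathbb Z[s]}$ vanishes at $e^{\pi i/r}$ for all large $r$. We show $g=0$, following Habiro [H1].

By Galois conjugation, $g$ vanishes at every root of unity of large even order. Fix any root of unity $\xi$. For $\eta$ of order $2^j$, the Taylor series of $g$ in $\mathbb Z[\xi][[s-\xi]]$ converges 2-adically at $\xi\eta$ to $g(\xi\eta)$, which is zero for large $j$. By Weierstrass preparation, a series of this kind with infinitely many zeros in the open unit disc is zero. So all Taylor series of $g$ vanish, and $g=0$.

This proves uniqueness. Topological invariance and the skein relations follow because they hold for every $\tau_{N,r}$. The identity $\mathbf H(M,\emptyset)|_{a=s^N}=J_M^N$ follows in the same way. For $M=S^3$, take $L=\emptyset$. ∎

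## 7. Proof of Theorem 2

Take $K=\emptyset$, let $\xi$ be a square root of $\zeta$ of order $2r$, and take $\sigma=s$. We first note that
$$\langle L;F^\pm_{\lambda^1},\dots,F^\pm_{\lambda^m}\rangle\in\mathbb Q(s)[t^{\pm1}].\tag{15}$$
Indeed, the parity in $a$ of a framed HOMFLY polynomial is that of the writhe plus the number of components. For a closed $n$-braid, this is the parity of $n$. The linking matrix of $L$ is zero, so $\langle L;Q_{\mu^1},\dots,Q_{\mu^m}\rangle$ has the parity of $\sum|\mu^i|$. The factors $(a/s)^{\pm|\mu^i|}$ in $F^\pm$ make the total even.

**Part 1.** By the Claim and (15), for each $n$ there is $f(t,s)\in\mathbb Q(s)[t^{\pm1}]$ with
$$J^N_M(\zeta e^{2\hbar})\equiv f(\zeta^Ne^{2N\hbar},\xi e^\hbar)\pmod{\hbar^n}\qquad\text{for all }N.$$
Every coefficient on the right is a polynomial in $N$ on each residue class modulo $r$.

**Part 2.** Let $\mathcal P$ be the set of partitions with $|D_\lambda|=1$, that is, with no content congruent to $-N$ modulo $r$. If $N_0=0$, it contains only the empty partition. Otherwise it consists of the partitions inside the $N_0\times(r-N_0)$ rectangle. Put
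$$y^\pm=\sum_{\lambda\in\mathcal P}\gamma_\lambda^\pm F_\lambda^\pm .$$
By (4), (7) and (9), we have $\|y^\pm\|_0\le1$ and $\|\omega^\pm-y^\pm\|_H<1$. By (R), $J^N_M(\zeta)$ is obtained from
$$W(t,s)=\langle L;y^{-\kappa_1},\dots,y^{-\kappa_m}\rangle$$
by setting $t=q^N$ and then $s=\xi$. The two-variable expression $W$ depends on $N$ only through $N_0$. If $N_0=0$, it equals $1$.

Suppose $N_0>0$. We check that the coefficients of $W$, as a Laurent polynomial in $t$, are regular at $s=\xi$. All hook lengths of the partitions involved are less than $r$, so:

* $\gamma^\pm_\lambda$ is regular.
* The entries of the Jacobi–Trudi determinant for $\rho_q(\mathsf s_{\lambda/\mu})$ have denominators $(q;q)_k$ with $k<r$.
* Each $Q_\mu$ is an integral combination of closed braids divided by the product of its quantum hook lengths [AM].
* Ordinary HOMFLY polynomials have only powers of $s-s^{-1}$ as denominators, and $r\ge2$.

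Hence $J^N_M(\zeta)=W(\zeta^N,\xi)=W(\zeta^{N_0},\xi)=J_M^{N_0}(\zeta)$.

**Part 3.** Let $T$ be the shift $N\mapsto N+1$. Let $b_k$ be the value at $N=1$ of $p_k(T)J_M$, where $p_k(T)=\prod_{j=0}^{k-1}(T-q^j)$. The identity
$$T^{N-1}=\sum_k\binom{N-1}k_q\,p_k(T)$$
gives the stated expansion.

At $\zeta$, the polynomial $p_k(T)$ lies in the ideal $(\hbar,T^r-1)^{\lfloor k/r\rfloor}$. By part 1, the sequence $J^N_M \bmod \hbar^n$ is annihilated by a power of $T^r-1$. So the order of vanishing of $b_k$ at each root of unity tends to infinity. This says exactly that $b_k\to0$ in $\widehat{\mathbb Z[q]}$.

**Part 4.** Suppose $J_M^N=\sum_k\beta_k\prod_{j=1}^k(q^N-q^j)$ with $\beta_k\in\widehat{\mathbb Z[q]}$. Only $k=0$ and $k=1$ contribute to the coefficient of $q-1$, so that coefficient is an affine function of $N$. But it is a nonzero constant multiple of $N(N^2-1)$ times the Casson invariant [Le, KLO]. Hence the Casson invariant vanishes. ∎

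## References

* [AM] A. Aiston, H. Morton, *Idempotents of Hecke algebras of type A*, J. Knot Theory Ramifications 7 (1998).
* [BG] A. Beliakova, E. Gorsky, *Cyclotomic expansions for $gl_N$ link invariants via interpolation Macdonald polynomials*, Selecta Math. (2024).
* [H1] K. Habiro, *Cyclotomic completions of polynomial rings*, Publ. RIMS 40 (2004).
* [H2] K. Habiro, *Bottom tangles and universal invariants*, Algebr. Geom. Topol. 6 (2006).
* [H3] K. Habiro, *A unified Witten–Reshetikhin–Turaev invariant for integral homology spheres*, Invent. Math. 171 (2008).
* [HL] K. Habiro, T. Lê, *Unified quantum invariants for integral homology spheres associated with simple Lie algebras*, Geom. Topol. 20 (2016).
* [KL] T. Kerler, V. Lyubashenko, *Non-semisimple topological quantum field theories for 3-manifolds with corners*, Lecture Notes in Math. 1765 (2001).
* [KLO] T. Kuriya, T. Lê, T. Ohtsuki, *The perturbative invariants of rational homology 3-spheres can be recovered from the LMO invariant*, J. Topol. 5 (2012).
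* [KT] S. Khoroshkin, V. Tolstoy, *Extremal projector and universal R-matrix for quantized contragredient Lie (super)algebras*, in Quantum Groups and Related Topics (1992).
* [Le] T. Lê, *On perturbative PSU(n) invariants of rational homology 3-spheres*, Topology 39 (2000).
* [Lu] G. Lusztig, *Introduction to Quantum Groups* (1993).
* [Mac] I. Macdonald, *Symmetric Functions and Hall Polynomials*, 2nd ed. (1995).
* [ML] H. Morton, S. Lukac, *The Homfly polynomial of the decorated Hopf link*, arXiv (2001).
* [Mo] S. Morita, *Casson's invariant for homology 3-spheres and characteristic classes of surface bundles I*, Topology 28 (1989).
* [O] T. Ohtsuki (ed.), *Problems on invariants of knots and 3-manifolds*, Geom. Topol. Monogr. 4 (2002).
* [Su] S. Suzuki, *On the universal $sl_2$ invariant of boundary bottom tangles*, Algebr. Geom. Topol. 12 (2012).
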